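\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\sHom}{\mathcal{H}\mathit{om}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title[Contractions with one-dimensional fibres]{On extremal contractions with one-dimensional fibres in arbitrary characteristic}
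\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f\colon X\to Y$ be a contraction of a regular excellent scheme such that $-K_X$ is $f$-ample and the fibres have dimension at most one. We prove that $Y$ is regular and that $f$ is either a conic bundle or the blow-up of a regular subscheme of codimension two. This extends Ando's theorem to positive and mixed characteristic in every dimension. The main tool is a Kawamata--Viehweg vanishing theorem for one-dimensional fibres. On a smooth projective variety in positive characteristic, we also prove that a $K_X$-negative extremal ray can be contracted whenever no surface has all of its curves in the ray.
\end{abstract}

\maketitle

\section{\bf Introduction}

All schemes are assumed to be Noetherian, separated, excellent and finite-dimensional, and to admit dualizing complexes. Varieties are defined over an algebraically closed field. Our terminology follows Koll\'ar \cite{Ko13}.

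A {\it contraction} is a projective morphism $f\colon X\to Y$ of normal integral schemes with $f_*\OO_X=\OO_Y$. It is a {\it conic bundle} if $f$ is flat, $f_*\OO_X(-K_X)$ is locally free of rank $3$, and $-K_X$ embeds $X$ in the associated $\bP^2$-bundle as a family of conics.

Let $f$ be the contraction of a $K_X$-negative extremal ray of a smooth complex projective variety, and suppose that its fibres have dimension at most one. A theorem of Ando \cite{An} says that $Y$ is smooth and that $f$ is a conic bundle or the blow-up of a smooth subvariety of codimension two (see also \cite{Wi} and \cite[Theorem 4.1]{AW}). Both the construction of $f$ and its description rest on Kawamata--Viehweg vanishing, which is false in positive characteristic. This leads to the following problem.

\begin{prob}\label{prob1}
Does Ando's theorem hold in positive and mixed characteristic? Do the contractions that it describes exist in positive characteristic?
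\end{prob}

One-dimensional fibres are not free of pathologies.

\begin{example}[{\cite[Theorem 1.1]{Ta1}}]
In characteristics $2$ and $3$ there is a Mori fibre space with one-dimensional fibres whose total space is a klt fourfold and whose base is not klt. This cannot happen in characteristic $0$.
\end{example}

In dimension two the answer to Problem \ref{prob1} is classical. For smooth projective threefolds it was given by Koll\'ar \cite{Ko91}, who extended Mori's classification \cite{Mo82} to all characteristics. In higher dimension, Kanemitsu and Watanabe \cite{KW} constructed and described extremal contractions when the tangent bundle is nef. We know of no general answer in dimension at least $4$.

The first difficulty is the lack of a vanishing theorem.

\begin{prob}\label{prob2}
Which part of Kawamata--Viehweg vanishing survives for contractions with one-dimensional fibres?
\end{prob}

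Relative vanishing holds for surfaces \cite[Theorem 10.4]{Ko13}. By cutting with hyperplanes, this gives $R^{n-1}f_*\omega_X=0$ for resolutions of dimension $n$ (see \cite{BKR}). In dimension three, vanishing is known for log Fano contractions in characteristic $p>5$ by Bernasconi and Koll\'ar \cite{BK}, and for flopping contractions of smooth threefolds by Tanaka \cite[Proposition 6.10]{Ta2}.

Call a pair $(X,\Delta)$ {\it simple at a point $\xi$} if $\OO_{X,\xi}$ is regular and, near $\xi$, we have $\Delta=\sum a_i\,\mathrm{div}(x_i)$, where $x_1,\dots,x_d$ is a regular system of parameters and $0\le a_i<1$. Our answer to Problem \ref{prob2} needs this condition only at the generic points of the fibre.

\begin{thm}\label{vanishing}
Let $f\colon X\to Y$ be a contraction, and let $y\in Y$ be a point of residue characteristic $p>0$ whose fibre $F$ has dimension one. Let $D$ be a Weil divisor and $\Delta$ an effective $\bQ$-divisor on $X$. Assume that
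\begin{itemize}
\item[(i)] $D-(K_X+\Delta)$ is $\bQ$-Cartier, $f$-nef and $f$-big;
\item[(ii)] $(X,\Delta)$ is simple at every generic point of $F$.
\end{itemize}
Then $(R^if_*\OO_X(D))_y=0$ for all $i>0$.
\end{thm}

For instance, $R^1f_*\OO_X=0$ for all flipping contractions and all Mori fibre spaces of relative dimension one of terminal threefolds, including those in characteristics $2$, $3$ and $5$. Theorem \ref{vanishing} is sharp in two respects, for every $p$. It fails for two-dimensional fibres, by taking cones over Raynaud's surfaces \cite{Ra}. It also fails if ``simple'' is weakened to ``klt'', even on a smooth threefold (Example \ref{sharp}).

With Theorem \ref{vanishing} we settle the first half of Problem \ref{prob1}. There is no condition on the relative Picard number or on the residue fields.

\begin{thm}\label{ando}
Let $f\colon X\to Y$ be a contraction such that $X$ is regular, $-K_X$ is $f$-ample and all fibres have dimension at most one. Then $Y$ is regular, and one of the following holds:
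\begin{itemize}
\item[(I)] $f$ is the blow-up of a (possibly empty) regular closed subscheme of pure codimension two;
\item[(II)] $f$ is a conic bundle.
\end{itemize}
\end{thm}

If a ray has a contraction with fibres of dimension at most one, then no surface has all of its curves in the ray. This necessary condition turns out to be sufficient, which settles the second half of Problem \ref{prob1}.

\begin{thm}\label{contraction}
Let $X$ be a smooth projective variety in characteristic $p>0$, and let $\cR\subset\NE(X)$ be a $K_X$-negative extremal ray. Assume that no surface in $X$ has all of its curves in $\cR$. Then there is a contraction $f\colon X\to Y$ onto a smooth projective variety which contracts exactly the curves in $\cR$. It is a conic bundle or the blow-up of a smooth subvariety of codimension two.
\end{thm}

\begin{cor}\label{mmp}
Let $h\colon X\to T$ be a morphism of projective varieties in characteristic $p>0$, with $X$ smooth and all fibres of dimension at most one. Then there is a sequence $X=X_0\to\cdots\to X_m$ of smooth projective varieties over $T$, each morphism being the blow-up of a smooth subvariety of codimension two, such that either $K_{X_m}$ is nef over $T$ or $X_m$ has a conic bundle structure over $T$.
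\end{cor}

\begin{remark}
We make no claim about rays which contain all the curves of some surface. In particular, we do not prove the full contraction theorem in positive characteristic.
\end{remark}

Section \ref{prelim} states the results that we quote. In Section \ref{sec-van} we prove Theorem \ref{vanishing}, starting from vanishing up to finite covers, which is due to Hochster--Huneke and Bhatt. Section \ref{sec-class} proves Theorem \ref{ando} by bounding the degree of a scheme-theoretic fibre. Section \ref{sec-con} proves Theorem \ref{contraction}. In the birational case we first contract to an algebraic space, and then use Theorem \ref{ando} to obtain projectivity.

\section{\bf Preliminaries}\label{prelim}

For a contraction $f\colon X\to Y$, the sheaf $\omega_X=\OO_X(K_X)$ is the lowest cohomology sheaf of $\omega_X^\bullet=f^!\omega_Y^\bullet$. A $\bQ$-Cartier divisor is {\it $f$-nef} if it is nef on every fibre, and {\it $f$-big} if it is big on the generic fibre. The latter condition is empty when $f$ is birational.

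\subsection{The local setting}\label{setting}\

Let $(R,\fm,k)$ be a local ring and $f\colon X\to\Spec R$ a contraction whose closed fibre $F=X\otimes_Rk$ has dimension one. Then $F$ is connected, so all its components are curves. Put $n=\dim X$ and $I=\fm\OO_X$. The local ring of $X$ at any closed point has dimension $n$. A line bundle is $f$-ample if and only if it is ample on $F$.

Coherent sheaves on $X$ have no cohomology in degree $\ge2$, so $H^1(X,-)$ is right exact. The next consequence is used in the same way by Mori \cite{Mo88}.

\begin{lem}\label{generic}
If a map $\cF\to\cG$ of coherent sheaves is surjective at the generic points of $F$, then $H^1(X,\cF)\to H^1(X,\cG)$ is surjective.
\end{lem}
\begin{proof}
The support of the cokernel meets $F$ in a finite set, so it is finite over $R$. Hence the cokernel has no $H^1$, and right exactness applies.
\end{proof}

Suppose that $R$ is complete, normalize $\omega_R^\bullet$, and write $(-)^\vee$ for the Matlis dual. For a coherent sheaf $\cF$, the complex $R\sHom(\cF,\omega_X^\bullet[-n])$ lies in degrees $\ge0$, and its zeroth cohomology sheaf is $\sHom(\cF,\omega_X)$. The exact sequence of low degree terms, Grothendieck duality and local duality therefore give an injection
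\begin{equation}\label{duality}
H^1(X,\sHom(\cF,\omega_X))\hookrightarrow\mathrm{Ext}^{1-n}(\cF,\omega_X^\bullet)\cong H^{n-1}_F(X,\cF)^\vee ,
\end{equation}
which is functorial in $\cF$.

\subsection{Lipman's theorem}\

\begin{thm}[{\cite[Theorem 12.1]{Li}}]\label{lipman}
In the setting of Subsection \ref{setting}, assume that $H^1(X,\OO_X)=0$. A line bundle on $X$ of degree zero on every component of $F$ is trivial. A line bundle of positive degree on every component of $F$ is very ample over $R$.
\end{thm}

\begin{lem}[{cf. \cite[\S7]{Li}}]\label{basechange}
Assume that $H^1(X,\OO_X)=0$, and let $L$ be a globally generated line bundle on $X$. Then $H^1(F,L|_F)=0$ and
$$H^0(X,L)\otimes_Rk\cong H^0(F,L|_F).$$
In particular, $H^0(F,\OO_F)=k$, $\chi(\OO_F)=1$, and $H^0(X,L)$ is minimally generated by $\deg_k(L|_F)+1$ elements.
\end{lem}
\begin{proof}
By right exactness, globally generated coherent sheaves have no $H^1$. This applies to $L|_F$ and to $I\otimes L$. It remains to show that $H^0(I\otimes L)=\fm H^0(L)$.

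The ideal $H^0(X,I)\subset R$ is proper and contains $\fm$, so it equals $\fm$. Generators of $\fm$ thus give a surjection $\OO_X^a\to I$ which is surjective on global sections. Its kernel $\mathcal K$ has $H^1(\mathcal K)=0$. Since $\mathcal K\otimes L$ is a quotient of a sum of copies of $\mathcal K$, it has no $H^1$ either. Hence $H^0(L)^a\to H^0(I\otimes L)$ is surjective.
\end{proof}

\subsection{Vanishing up to finite covers}\

For a domain $S$, let $S^+$ be its integral closure in an algebraic closure of its fraction field. The following theorem goes back to Hochster and Huneke \cite{HH} in characteristic $p$ and is due to Bhatt \cite{Bh} in mixed characteristic. We use the form in \cite[Theorem 5.1]{Bh} and \cite[Corollary 3.7]{BMP}.

\begin{thm}\label{bhatt}
Let $(S,\fn)$ be an excellent normal local domain of residue characteristic $p>0$.
\begin{itemize}
\item[(i)] $H^i_\fn(S^+)=0$ for $i<\dim S$.
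\item[(ii)] Let $W$ be an integral projective $S$-scheme with closed fibre $W_0$, and let $L$ be an ample line bundle on $W$. For $i<\dim W$, every class in $H^i_{W_0}(W,L^{-1})$ pulls back to zero under some finite surjection $W'\to W$ with $W'$ normal and integral.
\end{itemize}
\end{thm}

\subsection{Rational curves and contraction criteria}\label{tools}\

The following results are used only in Section \ref{sec-con}. Here $X$ is a smooth projective variety of dimension $n$ over a field $k=\bar k$ of characteristic $p>0$.

\begin{enumerate}
\item (Cone theorem, \cite{Mo82}.) Every $K_X$-negative extremal ray is spanned by a rational curve and has the form $\NE(X)\cap H^\perp$ for a nef Cartier divisor $H$.

\item (\cite{MM}, \cite[II.5.8]{Ko96}.) Let $M$ be a nef $\bQ$-divisor and $C$ an integral curve with $K_X\cdot C<0$. Every point of $C$ lies on a rational curve $\Gamma$ with $M\cdot\Gamma\le 2n\,(M\cdot C)/(-K_X\cdot C)$.

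\item (\cite[II.1.7]{Ko96}.) Let $Q\to B$ be a flat projective family of reduced connected curves of arithmetic genus $0$ over a smooth variety. At a point $\varphi\colon Q_b\to X$, the scheme $\Hom_B(Q,X\times B)$ has dimension at least $\deg\varphi^*(-K_X)+n+\dim B$.

\item (\cite[Lemma 1.4]{Ke}.) Let $U\to W$ be a finite universal homeomorphism of $k$-schemes of finite type. For a large power $q$ of $p$, the Frobenius morphism $U\to U^{(q)}$ factors through $W$.

\item (\cite[Theorem 1.9]{Ke}.) Let $H$ be a nef Cartier divisor and $E$ a prime divisor such that $mH-E$ is ample for some $m>0$. If $H|_E$ is semiample, then so is $H$.

\item (\cite[Theorems 3.1 and 6.2]{Ar}.) Let $E\subset X$ be a closed subscheme with ideal $J$, and let $g\colon E\to V$ be a proper surjection onto a $k$-scheme of finite type. Assume that
\begin{itemize}
\item[(a)] for each coherent $\cF$, $R^1g_*(J^m\cF/J^{m+1}\cF)=0$ when $m\gg0$;
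\item[(b)] for each $m$, sections of $\OO_V$ lift locally on $V$ to $g_*(\OO_X/J^m)$.
\end{itemize}
Then $g$ extends to a proper morphism from $X$ to an algebraic space $Y\supset V$ of finite type, which maps $X\setminus E$ isomorphically onto $Y\setminus V$.
\end{enumerate}

\section{\bf When does $R^1f_*\OO_X(D)$ vanish?}\label{sec-van}

Vanishing on finite covers descends to $X$ when the covers split globally; see \cite{SS, BMP}. We observe that, for one-dimensional fibres, a splitting at the generic points of the fibre is enough.

\subsection{A splitting lemma}\

The lemma below is a form of the known fact that simple pairs are BCM-regular (cf. \cite{MSTWW}). We give a direct proof.

\begin{lem}\label{split}
Let $(S,\fn)$ be an excellent regular local ring of residue characteristic $p>0$, with regular parameters $x_1,\dots,x_d$. Let $0\ne g\in S$, and let $b$, $r$, $c_1,\dots,c_d$ be integers with $b>0$, $0\le c_i<b$, $b\mid r$ and $r>b\cdot\ord_\fn(g)$. Suppose that $T\subset S^+$ is a finite $S$-algebra and that $u\in T$ satisfies
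$$u^r=g\prod_i x_i^{rc_i/b}.$$
Then some $S$-linear map $T\to S$ sends $u$ to $1$.
\end{lem}
\begin{proof}
We may assume that $d>0$. By Theorem \ref{bhatt}(i),
$$S/\fn\otimes_S^LS^+\cong S/\fn\otimes_S^LR\Gamma_\fn(S^+)\cong S/\fn\otimes^L_SH^d_\fn(S^+)[-d].$$
The last complex has no cohomology in negative degrees, since $S/\fn$ has projective dimension $d$. By induction on the length, $\mathrm{Tor}_1^S(P,S^+)=0$ for every module $P$ of finite length. Thus
\begin{equation}\label{flat}
-\otimes_SS^+\text{ preserves injections of modules of finite length.}
\end{equation}
Choose $z_i\in S^+$ with $z_i^b=x_i$. The ring $S'=S[z_1,\dots,z_d]$ is regular local with regular parameters $z_i$, and $(S')^+=S^+$. So (\ref{flat}) also holds over $S'$.

We claim that $u\notin\fn S^+$. Write $u=h\prod z_i^{c_i}$, where $h\in S^+$ and $h^r=g$. Multiplication by $\prod z_i^{c_i}$ is an injection
$$S'/(z_1^{b-c_1},\dots,z_d^{b-c_d})\longrightarrow S'/(z_1^b,\dots,z_d^b).$$
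If $u\in\fn S^+$, then (\ref{flat}) gives $h\in(z_1,\dots,z_d)S^+$. Extend $\ord_\fn$ to a valuation $v$ of the fraction field of $S^+$. It is non-negative on $S^+$, and $v(z_i)=1/b$. Hence $\ord_\fn(g)/r=v(h)\ge1/b$, contrary to the choice of $r$. This proves the claim.

By (\ref{flat}), the transition maps in
$$H^d_\fn(S^+)=\varinjlim_j S^+/(x_1^j,\dots,x_d^j)S^+$$
are injective. So the class $[u/(x_1\cdots x_d)]$ is non-zero in $H^d_\fn(S^+)$, and hence in $H^d_\fn(T)$. The map $H^d_\fn(S)\to H^d_\fn(T)$ induced by $1\mapsto u$ is therefore injective on the socle, so it is injective. By local duality, evaluation at $u$ is a surjection $\Hom_S(T,S)\to S$.
\end{proof}

\subsection{Proof of Theorem \ref{vanishing}}\

\begin{proof}
Only $i=1$ needs an argument. Let $R$ be the completion of $\OO_{Y,y}$. By excellence, $X\times_Y\Spec R$ is normal. Its ring of global functions is $R$, so it is integral. This flat base change preserves the hypotheses, and we may work in the setting of Subsection \ref{setting} with $R$ complete.
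\smallskip

{\bf Step 1.} {\it Perturbation to an ample divisor.}

Put $N=D-K_X$ and $M=N-\Delta$. Since $M$ is $f$-big, there are an integer $m>0$ and an effective Cartier divisor $G$ such that $mM-G$ is $f$-ample. Choose $b>0$ such that $b\Delta$ is integral and $bM$ is Cartier. Let $r>m$ be a multiple of $b$ with $r>b\cdot\ord_\xi(G)$ for every generic point $\xi$ of $F$. Then
$$A:=M-\tfrac1rG=N-\Delta-\tfrac1rG$$
is $f$-ample, because $rA=(r-m)M+(mM-G)$. Moreover $rA$ is Cartier.
\smallskip

{\bf Step 2.} {\it Finite covers give surjections on $H^1$.}

Cover $X$ by finitely many open sets on which $rA$ is principal. Let $X_1$ be the normalization of $X$ in a finite extension of its function field containing an $r$-th root of each of the chosen equations. The pull-back of $A$ to $X_1$ is an ample Cartier divisor.

Let $\pi\colon X'\to X$ be any finite surjection from a normal integral scheme which factors through $X_1$. Since $N\ge A$, there is an inclusion
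$$j\colon\cF:=\OO_X(-N)\longrightarrow\cG:=\pi_*\OO_{X'}(-\pi^*A).$$
Fix a generic point $\xi$ of $F$, and put $S=\OO_{X,\xi}$ and $T=(\pi_*\OO_{X'})_\xi$. Then $\cF_\xi=\phi S$ and $\cG_\xi=\psi T$, where $\phi$ and $\psi^r$ are local equations on $X$ of $N$ and $rA$. So $j_\xi$ is the map $S\to T$ sending $1$ to $u=\phi/\psi$, and $u^r$ is a local equation of $r\Delta+G$.

Lemma \ref{split} applies by assumption (ii) and the choice of $r$. It shows that
$$j^*\colon\sHom(\cG,\omega_X)\longrightarrow\sHom(\cF,\omega_X)=\OO_X(D)$$
is surjective at $\xi$. By Lemma \ref{generic}, $j^*$ is surjective on $H^1$.
\smallskip

{\bf Step 3.} {\it Conclusion.}

Let $\langle\ ,\ \rangle$ denote the pairing given by (\ref{duality}). Take $\alpha\in H^1(X,\OO_X(D))$ and $\beta\in H^{n-1}_F(X,\cF)$. By Theorem \ref{bhatt}(ii), applied on $X_1$, we can choose $X'$ so that $j(\beta)=0$. By Step 2, $\alpha=j^*(\alpha')$ for some $\alpha'$. Functoriality gives
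$$\langle\alpha,\beta\rangle=\langle\alpha',j(\beta)\rangle=0.$$
As $\beta$ is arbitrary and (\ref{duality}) is injective, $\alpha=0$.
\end{proof}

\begin{cor}\label{kodaira}
Let $f\colon X\to Y$ be a contraction with $X$ regular and all fibres of dimension at most one. Then $R^1f_*(\omega_X\otimes L)=0$ for every $f$-nef and $f$-big line bundle $L$. In particular, $R^1f_*\omega_X=0$ if $f$ is birational.
\end{cor}
\begin{proof}
At points of positive residue characteristic, this is Theorem \ref{vanishing}. At the other points $\OO_{Y,y}$ is a $\bQ$-algebra, and the statement holds for fibres of any dimension by Murayama \cite[Theorem A]{Mu}.
\end{proof}

\subsection{The condition at the generic points}\

The following example is built from Raynaud's ruled surface. Tanaka \cite{Ta1} uses a similar boundary over imperfect fields.

\begin{example}\label{sharp}
By \cite{Ra}, in every characteristic $p>0$ there are a smooth projective curve $C$, an ample divisor $L$ on $C$, and a rank two bundle $\cE$ with $\det\cE=\OO_C(L)$, such that a section of $\Sym^p\cE\otimes\OO_C(-pL)$ defines a smooth curve $\Gamma\subset\bP(\cE)$.

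For a sufficiently ample divisor $B$, let $\rho\colon X=\Spec_C\Sym(\cE(B))\to C$. The map $f\colon X\to\Spec H^0(X,\OO_X)$ is a birational contraction of a smooth threefold, and it contracts only the zero section. Let $\widehat\Gamma\subset X$ be the cone over $\Gamma$. Then
$$K_X\sim\rho^*(K_C+L+2B),\qquad\widehat\Gamma\sim-p\,\rho^*(L+B).$$
Put $\Delta=\frac{2-\epsilon}{p}\widehat\Gamma$ for a small rational $\epsilon>0$, and $D=\rho^*K_C$. The blow-up of the zero section is a log resolution with discrepancy $-1+\epsilon$, so $(X,\Delta)$ is klt. The divisor
$$D-(K_X+\Delta)\sim_\bQ\rho^*((1-\epsilon)L-\epsilon B)$$
is $f$-ample. However, $H^1(X,\OO_X(D))$ contains $H^1(C,\omega_C)\ne0$.
\end{example}

\section{\bf Classification}\label{sec-class}

This section proves Theorem \ref{ando}. Near a point with finite fibre, $f$ is an isomorphism. So we fix $y\in Y$ with one-dimensional fibre and use the notation of Subsection \ref{setting} with $R=\OO_{Y,y}$. Set
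$$L=\omega_X^{-1},\qquad d=\deg_k(L|_F)\ge1.$$
By Corollary \ref{kodaira}, $H^1(X,\OO_X)=0$. By Theorem \ref{lipman} and Lemma \ref{basechange}, $L$ is very ample and $H^0(X,L^j)$ is minimally generated by $jd+1$ elements. Right exactness gives $H^1(F,\omega_X|_F)=H^1(X,\omega_X)\otimes k$, while $\chi(\omega_X|_F)=1-d$. Hence
\begin{equation}\label{degree}
d\le1+\dim_k\big(H^1(X,\omega_X)\otimes_Rk\big).
\end{equation}

\subsection{The birational case}\

\begin{proof}[Proof of Theorem \ref{ando} when $f$ is birational]
Here $\dim R=n$. By Corollary \ref{kodaira} and (\ref{degree}), $d=1$. Two generators of $H^0(X,L)$ therefore give a closed embedding $X\subset\bP^1_R$, and $F=\bP^1_k$.

We first show that $R$ is regular. Since $F$ and $X$ are regular, $I/I^2$ is a vector bundle of rank $n-1$ on $F$. It is globally generated, and it has degree $1$ by adjunction. Thus
$$I/I^2\cong\OO^{n-2}\oplus\OO(1).$$
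Put $J_j=H^0(X,I^j)\subset R$. As $H^1(X,I^{j+1})=0$, we have
$$\bigoplus_jJ_j/J_{j+1}=\bigoplus_jH^0(F,\Sym^j(I/I^2)).$$
This algebra is generated by $n$ elements of degree one. Lift them to $x_1,\dots,x_n\in J_1=\fm$. Then $\fm=(x_1,\dots,x_n)+J_j$ for all $j\ge1$. By the theorem on formal functions, $J_j\subset\fm^2$ for $j\gg0$. So $\fm=(x_1,\dots,x_n)$ and $R$ is regular.

Now $X$ is a prime divisor in $\bP^1_R$ which has degree one on the generic fibre and contains the closed fibre. Since $R$ is factorial, $X$ has an equation $\alpha s+\beta t=0$ with $\alpha,\beta\in\fm$, where $s,t$ are homogeneous coordinates. If $\alpha$ and $\beta$ were dependent in $\fm/\fm^2$, a change of coordinates would give $\beta\in\fm^2$, and $X$ would not be regular at the point $s=0$ of $F$. Hence $\alpha,\beta$ are part of a regular system of parameters, and $X$ is the blow-up of $(\alpha,\beta)$.

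Returning to $Y$, let $Z\subset Y$ be the reduced closed subscheme of points with one-dimensional fibre. We have shown that $Y$ and $Z$ are regular, that $Z$ has pure codimension two, and that the birational map $X\dashrightarrow\mathrm{Bl}_ZY$ is an isomorphism over each local ring of $Y$. This gives (I).
\end{proof}

\subsection{The case of relative dimension one}\

\begin{proof}[Proof of Theorem \ref{ando} when $f$ is not birational]
Here $\dim R=n-1$. The assertions descend along faithfully flat extensions, so we replace $R$ by the completion of its strict henselization. This extension preserves the maximal ideal and is separable algebraic on residue fields. Hence $X$ stays regular and $\omega_X$ is replaced by its pull-back. Now $R$ is complete and $k$ is infinite.

The generic fibre is a regular curve of arithmetic genus $0$, on which $L$ has degree $2$. So $H^0(X,L^j)$ has rank $2j+1$, and $d\ge2$. We show that $d=2$.
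\smallskip

{\bf Case 1.} $F$ is reducible.

Since $H^0(F,\OO_F)=k$, the scheme $F$ has no embedded points. Choose $W\in|L|$ containing no component of $F$ and no point where two components meet. Then $W$ is finite over $R$, say $W=\Spec B$, and $d=\dim_k(B\otimes k)$.

The divisor $W$ has no embedded points, and each of its components has dimension $n-1$, so dominates $\Spec R$. Thus $B$ is torsion-free of rank $2$. As $W$ meets every component of $F$, it has at least two closed points. Since $R$ is complete, $B=B_1\times B_2$ with both factors torsion-free of rank one. Normality of $R$ gives $B_1=B_2=R$. Hence $d=2$.
\smallskip

{\bf Case 2.} $F$ is irreducible.

Let $\omega_R$ be the canonical module of $R$, and $U\subset\Spec R$ the regular locus. Since the fibres have dimension one, the complement of $f^{-1}(U)$ has codimension at least two in $X$. The pull-back of $\omega_R|_U$ extends to a line bundle $P$ on the regular scheme $X$, and
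$$H^0(X,P)=H^0(U,\omega_R)=\omega_R.$$
If $P$ had non-zero degree on $F$, then $P$ or $P^{-1}$ would be $f$-ample. This is impossible, because $P$ is trivial on the generic fibre. So $P\cong\OO_X$ by Theorem \ref{lipman}, and $\omega_R\cong R$.

Dualizing $R\Gamma(X,\OO_X)=R$ gives $R\Gamma(X,\omega_X)[n]\cong\omega_R^\bullet$. Hence $H^1(X,\omega_X)\cong\omega_R\cong R$, and (\ref{degree}) gives $d=2$.
\smallskip

In both cases $H^0(X,L^j)$ has rank $2j+1$ and is generated by $2j+1$ elements, so it is free for every $j\ge0$. Therefore $X$ is flat over $R$, and $R$ is regular because $X$ is. Finally, $L$ embeds $X$ in $\bP^2_R$. The fibres have Hilbert polynomial $2j+1$, so they are conics. This gives (II).
\end{proof}

\section{\bf When is an extremal ray contractible?}\label{sec-con}

Let $X$ and $\cR$ be as in Theorem \ref{contraction}. We may assume that $n=\dim X\ge2$. The labels (1)--(6) refer to Subsection \ref{tools}. As in \cite{Ko91, KW}, we build the contraction from families of rational curves.

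By (1), choose a nef Cartier divisor $H$ with $\NE(X)\cap H^\perp=\cR$. If a divisor $D$ is positive on $\cR$, then $D+mH$ is ample for $m\gg0$ by Kleiman's criterion. After replacing $H$ by a multiple, we may thus assume that $A=H-K_X$ is ample. An {\it $\cR$-curve} is an integral curve $C$ with $H\cdot C=0$. Its {\it degree} is $A\cdot C=-K_X\cdot C$.

\subsection{A finiteness lemma}\

\begin{lem}\label{finite}
Let $\Sigma\subset X$ be a point or an $\cR$-curve. For each $d$, only finitely many $\cR$-curves of degree at most $d$ meet $\Sigma$.
\end{lem}
\begin{proof}
These curves form a constructible subset of a Chow variety. If it is infinite, it contains a one-parameter family. Resolving the total space of this family, we get a smooth projective surface $S$ fibred over a curve, and a morphism $u\colon S\to X$ whose image is a surface. The class $\Phi$ of a fibre satisfies $u^*H\cdot\Phi=0$.

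The closed set $u^{-1}(\Sigma)$ meets infinitely many fibres, so it contains a curve $\Sigma'$ with $\Sigma'\cdot\Phi>0$. We have $u^*H\cdot\Sigma'=0$. For $m\gg0$, the class $\Sigma'+m\Phi$ has positive square and is orthogonal to the nef class $u^*H$. By the Hodge index theorem, $u^*H\equiv0$. So all curves of $u(S)$ lie in $\cR$, contrary to the hypothesis.
\end{proof}

\subsection{Proof of Theorem \ref{contraction} and Corollary \ref{mmp}}\

\begin{proof}[Proof of Theorem \ref{contraction}]
It suffices to find a morphism to a projective variety which contracts exactly the $\cR$-curves. Its fibres have dimension at most one by hypothesis, so Theorem \ref{ando} applies to its Stein factorization.
\smallskip

{\bf Case 1.} $H$ is not big.

Let $\nu\le n-1$ be the largest integer with $H^\nu\cdot A^{n-\nu}>0$, and put $M=H+\epsilon A$ for a small rational $\epsilon>0$. Then
$$H\cdot M^{n-1}\le M^n=O(\epsilon^{n-\nu}),\qquad A\cdot M^{n-1}\ge\epsilon^{n-1-\nu}.$$
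Since $-K_X=A-H$, we can fix $\epsilon$ so that $-K_X\cdot M^{n-1}>2nM^n$. Apply (2) to general complete intersection curves for a multiple of $M$. It follows that a general point of $X$ lies on a curve $\Gamma$ with $M\cdot\Gamma<1$. Such a curve is an $\cR$-curve of degree less than $1/\epsilon$.

Hence there is an irreducible closed subvariety $V$ of a Chow variety of $X$ whose general members are $\cR$-curves covering a dense subset of $X$. Every member of $V$ is a connected cycle, and its components are $\cR$-curves because $H$ is nef. Let $U\subset V\times X$ be the irreducible component of the incidence set which dominates $V$, with its reduced structure. The projection $e\colon U\to X$ is surjective.

The members of $V$ are connected and have bounded degree. By repeated use of Lemma \ref{finite}, only finitely many of them pass through a given point. So $e$ is finite. If its separable degree were at least two, then a general member of $V$ would meet another integral member at each of its general points. It would then meet infinitely many of them, against Lemma \ref{finite}.

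Thus $e$ is purely inseparable, and it is a universal homeomorphism because $X$ is normal. By (4) we obtain a morphism $X\to U^{(q)}\to V^{(q)}$. It contracts the general members of $V$, and each of its fibres lies in a member of $V$. So it contracts exactly the $\cR$-curves.
\smallskip

{\bf Case 2.} $H$ is big.

By Kodaira's lemma there is a prime divisor $E$ which is negative on $\cR$. It contains every $\cR$-curve. Call a rational $\cR$-curve of degree one a {\it line}. Cycles of degree one are integral, so the lines form a closed subset $V$ of a Chow variety. Let $U\subset V\times E$ be the incidence set, with its reduced structure. By Lemma \ref{finite}, $U\to E$ is finite. In particular, $\dim V\le n-2$.
\smallskip

{\bf Step 1.} {\it Every rational $\cR$-curve is a line, and the lines cover $E$.}

Let $\varphi\colon\bP^1\to X$ be the normalization of a rational $\cR$-curve of degree $d$. Such curves exist by (1). By (3), $\Hom(\bP^1,X)$ has dimension at least $n+d$ at $\varphi$. The nearby maps are birational onto $\cR$-curves of degree $d$. Evaluation at $0\in\bP^1$ sends them to $E$, with fibres of dimension at most $\dim\mathrm{Aut}(\bP^1,0)=2$ by Lemma \ref{finite}. Hence $n+d\le(n-1)+2$. So $d=1$ and the evaluation map dominates $E$. As $U\to E$ is proper, it is surjective.
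\smallskip

{\bf Step 2.} {\it Distinct lines are disjoint.}

Suppose that two distinct lines meet. Consider the family of conics
$$Q=\{xy=tz^2\}\subset\bP^2\times\mathbb A^1.$$
There is a morphism $\varphi\colon Q_0\to X$ which maps the two components of $Q_0$ birationally onto these lines. By (3), $\varphi$ lies on an irreducible component $\mathcal H$ of $\Hom_{\mathbb A^1}(Q,X\times\mathbb A^1)$ of dimension at least $n+3$.

The maps whose image is contained in a single line form a closed subset of $\mathcal H$, because $Q$ is flat over $\mathbb A^1$ and $V$ is proper. This subset does not contain $\varphi$. By Step 1, it contains all points of $\mathcal H$ with $t\neq0$. So a general point of $\mathcal H$ is a map from $Q_0$ which is birational onto two distinct lines.

The first line depends on at most $n-2$ parameters. Once it is fixed, Lemma \ref{finite} leaves finitely many choices for the second line and for the branches at which the two are joined. Each parametrization then depends on two parameters. Hence $\dim\mathcal H\le n+2$, a contradiction.
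\smallskip

{\bf Step 3.} {\it The divisor $E$ is a $\bP^1$-bundle over a smooth projective variety.}

By Steps 1 and 2, the finite morphism $U\to E$ is bijective, hence a universal homeomorphism. By (4), there is a surjection $g\colon E\to V^{(q)}$ whose fibres are, as sets, the lines.

We apply (6) with $J=\OO_X(-E)$, following Keel \cite{Ke}. Since $J/J^2$ is $g$-ample, condition (a) holds by Serre vanishing. Choose a power $q'$ of $p$ such that $R^1g_*(J^m/J^{m+1})=0$ for all $m\ge q'$. Let $a$ be a function on an affine open subset of $V^{(q)}$. The $q'$-th powers of local lifts of $g^*a$ agree modulo $J^{q'}$, so they define a section of $\OO_X/J^{q'}$. By the choice of $q'$, this section lifts to $\OO_X/J^m$ for every $m\ge q'$. So (b) holds after composing $g$ with $V^{(q)}\to V^{(qq')}$.

After Stein factorization, we obtain a proper birational morphism $X\to Y$ to a normal algebraic space, whose positive-dimensional fibres are the lines. The divisor $-K_X$ is relatively ample, so Theorem \ref{ando} applies over the \'etale charts of $Y$. It shows that $Y$ is smooth and that $X$ is the blow-up of a smooth closed subspace $Z$ of codimension two. As $Z$ is finite over $V^{(qq')}$, it is projective. The exceptional divisor is the $\bP^1$-bundle $\pi\colon E=\bP(N^*)\to Z$, where $N^*$ is the conormal bundle of $Z$.
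\smallskip

{\bf Step 4.} {\it $H$ is semiample.}

Write $H|_E=\pi^*H_Z$, and put $\zeta=-E|_E$ and $c=c_1(N^*)$. Adjunction gives $K_X|_E=-\zeta+\pi^*(K_Z+c)$. Choose $m$ such that $mH-E$ is ample, and let $B$ be a sufficiently small ample $\bQ$-divisor on $Z$. Then the two classes
\begin{align*}
A|_E-\pi^*B&=\zeta+\pi^*(H_Z-K_Z-c-B),\\
(mH-E)|_E&=\zeta+\pi^*(mH_Z)
\end{align*}
are ample. For a curve $\gamma\subset Z$, their product on the surface $\pi^{-1}(\gamma)$ equals
$$\big((m+1)H_Z-K_Z-B\big)\cdot\gamma .$$
So the divisor in parentheses is nef, and $(m+1)H_Z-K_Z$ is ample.

It follows that $K_Z$ is negative on every non-zero class of the face $\NE(Z)\cap H_Z^\perp$. If this face were non-zero, it would contain a curve $\gamma$, by (1) applied to $Z$. All curves of $\pi^{-1}(\gamma)$ would then lie in $\cR$, contrary to the hypothesis. Hence $H_Z$ is ample by Kleiman's criterion.

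Thus $H|_E$ is semiample, and so is $H$ by (5). A multiple of $H$ defines the required morphism.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mmp}]
Let $B$ be ample on $T$. If $K_X$ is not nef over $T$, then the face $\NE(X)\cap(h^*B)^\perp$ contains a $K_X$-negative extremal ray. A surface with all of its curves in this ray would lie in a fibre of $h$, so there is none. Theorem \ref{contraction} gives a contraction $X\to X_1$, through which $h$ factors. If it is a conic bundle, we stop. Otherwise $X_1$ is smooth, the fibres of $X_1\to T$ have dimension at most one, and $\rho(X_1)<\rho(X)$. We conclude by induction on the Picard number.
\end{proof}

\begin{thebibliography}{99}

\bibitem{An} T. Ando, {\em On extremal rays of the higher dimensional varieties}, Invent. Math. {\bf 81} (1985), 347--357.

\bibitem{AW} M. Andreatta, J. A. Wi\'sniewski, {\em A view on contractions of higher dimensional varieties}, Proc. Sympos. Pure Math. {\bf 62}, Part 1 (1997), 153--183.

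\bibitem{Ar} M. Artin, {\em Algebraization of formal moduli II. Existence of modifications}, Ann. of Math. {\bf 91} (1970), 88--135.

\bibitem{BKR} J. Baudin, T. Kawakami, L. R\"osler, {\em On Grauert--Riemenschneider vanishing for Cohen--Macaulay schemes of klt type}, arXiv:2506.21381.

\bibitem{BK} F. Bernasconi, J. Koll\'ar, {\em Vanishing theorems for threefolds in characteristic $p>5$}, arXiv:2012.08343.

\bibitem{Bh} B. Bhatt, {\em Cohen--Macaulayness of absolute integral closures}, arXiv:2008.08070.

\bibitem{BMP} B. Bhatt, L. Ma, Zs. Patakfalvi, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, {\em Globally $+$-regular varieties and the minimal model program for threefolds in mixed characteristic}, Publ. Math. IH\'ES {\bf 138} (2023), 69--227.

\bibitem{HH} M. Hochster, C. Huneke, {\em Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. {\bf 135} (1992), 53--89.

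\bibitem{KW} A. Kanemitsu, K. Watanabe, {\em Projective varieties with nef tangent bundle in positive characteristic}, arXiv:2012.09419.

\bibitem{Ke} S. Keel, {\em Basepoint freeness for nef and big line bundles in positive characteristic}, Ann. of Math. {\bf 149} (1999), 253--286.

\bibitem{Ko91} J. Koll\'ar, {\em Extremal rays on smooth threefolds}, Ann. Sci. \'Ecole Norm. Sup. {\bf 24} (1991), 339--361.

\bibitem{Ko96} J. Koll\'ar, {\em Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{Ko13} J. Koll\'ar, {\em Singularities of the minimal model program}, Cambridge Univ. Press, 2013.

\bibitem{Li} J. Lipman, {\em Rational singularities, with applications to algebraic surfaces and unique factorization}, Publ. Math. IH\'ES {\bf 36} (1969), 195--279.

\bibitem{MSTWW} L. Ma, K. Schwede, K. Tucker, J. Waldron, J. Witaszek, {\em An analogue of adjoint ideals and PLT singularities in mixed characteristic}, J. Algebraic Geom. {\bf 31} (2022), 497--559.

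\bibitem{MM} Y. Miyaoka, S. Mori, {\em A numerical criterion for uniruledness}, Ann. of Math. {\bf 124} (1986), 65--69.

\bibitem{Mo82} S. Mori, {\em Threefolds whose canonical bundles are not numerically effective}, Ann. of Math. {\bf 116} (1982), 133--176.

\bibitem{Mo88} S. Mori, {\em Flip theorem and the existence of minimal models for $3$-folds}, J. Amer. Math. Soc. {\bf 1} (1988), 117--253.

\bibitem{Mu} T. Murayama, {\em Relative vanishing theorems for $\bQ$-schemes}, arXiv:2101.10397.

\bibitem{Ra} M. Raynaud, {\em Contre-exemple au ``vanishing theorem'' en caract\'eristique $p>0$}, in: C. P. Ramanujam---a tribute, Springer, 1978, 273--278.

\bibitem{SS} K. Schwede, K. E. Smith, {\em Globally $F$-regular and log Fano varieties}, Adv. Math. {\bf 224} (2010), 863--894.

\bibitem{Ta1} H. Tanaka, {\em Pathologies on Mori fibre spaces in positive characteristic}, arXiv:1609.00574.

\bibitem{Ta2} H. Tanaka, {\em Elliptic singularities and threefold flops in positive characteristic}, arXiv:2308.08118.

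\bibitem{Wi} J. A. Wi\'sniewski, {\em On contractions of extremal rays of Fano manifolds}, J. Reine Angew. Math. {\bf 417} (1991), 141--157.

\end{thebibliography}

\end{document}
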